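# Symanzik's expansion for lattice $\Phi^4_3$ via stochastic observables

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the lattice $\Phi^4_3$ model on a torus approaches its continuum limit in the way predicted by Symanzik, at every coupling and mass. Correlation functions have asymptotic expansions to all orders in the lattice spacing $\varepsilon$ and in $\log\varepsilon$, generated by a local effective Lagrangian. The insertions of this Lagrangian are in general not random variables. Following an idea of Gubinelli and Paulovics, we construct them as martingales along the scales, starting from approximate solutions of the flow equation. We also show that finitely many local corrections to the lattice action reduce the error to $O(\varepsilon^N)$, for any $N$. For the nearest-neighbour action the exact rate of convergence is $\varepsilon\log(1/\varepsilon)$.

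## Table of contents

1. Introduction
2. General theory of coarse-graining
3. The Polchinski equation of $\Phi^4_3$
4. The continuum theory and its observables
5. Symanzik expansion, improved actions
6. The leading lattice artefact

Appendix A. Multipliers and asymptotic expansions

# 1 Introduction

Numerical work on a Euclidean field theory is done at a positive lattice spacing $\varepsilon$, and continuum values are found by extrapolation. The form of the extrapolation rests on a hypothesis of Symanzik [19]. At distances much larger than $\varepsilon$, a lattice theory should agree to all orders in $\varepsilon$ with a continuum theory of action

$$“S_{\mathrm{eff}}=S_{\mathrm{cont}}+\varepsilon L_1+\varepsilon^2L_2+\cdots”\tag{1.1}$$

Here the $L_k$ are integrals of local composite fields, with coefficients depending logarithmically on $\varepsilon$. It should then be possible to cancel the errors to any order by local corrections to the lattice action, a procedure called *improvement*. Both statements are understood order by order in the coupling. Beyond perturbation theory they are working assumptions, see [20]. In this paper we prove both for the $\Phi^4_3$ model on a torus.

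The first difficulty is to give a meaning to (1.1). The term $L_2$ contains $\sum_i\int(\partial_i^2\phi)^2$, which has infinite variance after Wick ordering even for the free field. So the coefficients of the expansion cannot be expectations against densities on the continuum probability space.

Gubinelli and Paulovics [10] met this obstruction for local observables of the sine–Gordon model. They define an observable as a martingale in the filtration of the scales, which need not have a terminal value. They construct it from a *germ*, that is, a solution of the flow equation to high but finite order, and control the defect by Itô's formula. We apply this idea to the density of the lattice theory relative to the continuum theory at a finite resolution. Its expansion coefficients are such martingales.

Let $\Lambda_0:=(\mathbb R/\mathbb Z)^3$ and $\Lambda_\varepsilon:=(\varepsilon\mathbb Z/\mathbb Z)^3$ for $\varepsilon^{-1}\in\mathbb N$. Other side lengths reduce to this case by scaling. For $\lambda>0$ and $m^2\in\mathbb R$, let $\nu_\varepsilon\propto e^{-S_\varepsilon}\mathrm d\phi$, where

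$$S_\varepsilon(\phi):=\varepsilon^3\sum_{x\in\Lambda_\varepsilon}\Big[\frac12|\nabla_\varepsilon\phi|^2+\frac\lambda4\phi^4+\frac12\Big(m^2-\frac{3\lambda c_\omega}{\varepsilon}+\alpha\lambda^2\log\frac1\varepsilon\Big)\phi^2\Big](x).\tag{1.2}$$

The counterterms are the usual ones:

$$\omega(p):=\sum_{i=1}^3(2-2\cos p_i),\qquad c_\omega:=\int_{[-\pi,\pi]^3}\frac{\mathrm dp}{(2\pi)^3\omega(p)},\qquad\alpha:=\frac3{8\pi^2}.$$

The limit $\nu$ of $\nu_\varepsilon$ is the $\Phi^4_3$ measure. Its existence is known, and also follows from our argument.

Let $\mathcal O_{P,b}$ be the set of measurable functions $F$ of the Fourier modes $(\hat\phi(p))_{|p|\le P}$ such that $|F|\le(1+\sum_{|p|\le P}|\hat\phi(p)|)^b$. A *local functional of dimension $\Delta$* is a real linear combination of terms

$$\int\partial^{\beta_1}\phi\cdots\partial^{\beta_n}\phi,\qquad n\ge2\text{ even},\qquad \frac n2+\sum_i|\beta_i|=\Delta.$$

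Let $L=(L_k)_{k\ge1}$, where $L_k$ is a sum of local functionals of dimension at most $3+k$. In Section 4 we construct martingales $(\mathfrak D^{(k)}_\mu)_\mu$, indexed by a dyadic momentum scale $\mu$. They are the renormalised Taylor coefficients in $\varepsilon$ of the normalised weight $\exp(-\sum_k\varepsilon^kL_k)$. The construction involves only the continuum theory. For $F\in\mathcal O_{P,b}$, the number

$$\langle F\rangle_L^{(k)}:=\mathbb E[F\,\mathfrak D_\mu^{(k)}],\qquad\mu\ge2P,$$

does not depend on $\mu$. It is a polynomial in the coefficients of $L_1,\dots,L_k$, and $\langle F\rangle^{(0)}_L=\nu(F)$.

**Theorem 1.1.** *Let $\lambda>0$ and $m^2\in\mathbb R$. There is a sequence $L$ as above, invariant under the symmetries of the cubic lattice and with coefficients polynomial in $\log\varepsilon$, for which the following holds. For all $N,b$ there is a $C$ such that, for all small $\varepsilon$, all $P\ge1$ and all $F\in\mathcal O_{P,b}$,*

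$$\Big|\nu_\varepsilon(F)-\sum_{k=0}^N\varepsilon^k\langle F\rangle^{(k)}_L\Big|\le CP^C\varepsilon^{N+1/2}.\tag{1.3}$$

The bound is polynomial in $P$, so all Schwinger functions have complete expansions as distributions. The case $b=0$ gives an expansion in total variation for the law of any finite set of modes.

The second result is improvement to all orders.

**Theorem 1.2.** *Let $\lambda>0$, $m^2\in\mathbb R$ and $N,b\in\mathbb N$. There is a polynomial lattice action, invariant under the lattice symmetries, whose Gibbs measure $\nu_\varepsilon^{\mathrm{imp}}$ satisfies*

$$|\nu^{\mathrm{imp}}_\varepsilon(F)-\nu(F)|\le CP^C\varepsilon^N$$

*for all small $\varepsilon$, all $P\ge1$ and all $F\in\mathcal O_{P,b}$. Its degree and its range in lattice units do not depend on $\varepsilon$. Its coefficients are determined by finitely many orders of perturbation theory.*

Finally we identify the leading error for (1.2). It involves the lattice constant

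$$\xi:=\lim_{r\to0}\Big(\int_{[-\pi,\pi]^3\cap\{|p|>r\}}\frac{\mathrm dp}{(2\pi)^3\omega(p)^2}-\frac1{2\pi^2r}\Big).$$

Its known value is $4\pi\xi=0.152859\ldots$, see [1]; it can also be read off from the expansion of the cubic lattice Green function in [12]. We use only that $\xi\neq0$, and only for the lower bound below.

**Theorem 1.3.** *In Theorem 1.1 one has, for a constant $c_*$ independent of $\lambda,m^2,\varepsilon$,*

$$L_1=-\frac94\xi\lambda^2\int\phi^4+\frac12\Big(\frac{45\,\xi}{8\pi^2}\lambda^3\log\frac1\varepsilon-3\xi\lambda m^2+c_*\lambda^3\Big)\int\phi^2.$$

*For every sufficiently large fixed $P$, the total variation distance between the laws of $(\hat\phi(p))_{|p|\le P}$ under $\nu_\varepsilon$ and $\nu$ is of exact order $\varepsilon\log(1/\varepsilon)$.*

The volume is fixed throughout, and we make no claim of uniformity in it. The proof uses superrenormalisability and does not apply in four dimensions.

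## 1.1 Related literature

The effective action and the improvement programme are due to Symanzik [19]; see [14] for gauge theories and [20] for a review. The closest rigorous results that we know of are perturbative. Wieczerkowski [21] and Keller [13] treat improved actions with Polchinski's flow equation [17], and Borji and Kopper [5] apply flow equations to a lattice cutoff. Section 3 belongs to this line of work. The practical importance of the logarithms is shown in [2].

For three-dimensional scalar models, low-order improvement coefficients were computed by Arnold and Moore [1] and by Sun [18]. We claim no novelty for the coefficients in Theorem 1.3. What is new there is that they govern the nonperturbative measure.

Tightness or convergence for lattice $\Phi^4_3$ and its dynamics is proved in [16], [7], [11], [23], [8]. These works do not identify the error. To our knowledge, neither the complete expansion nor improvement to all orders has been proved before for this model outside perturbation theory.

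Martingale observables, germs and their coherence come from [10]. That paper builds on the use of approximate solutions of the flow equation in [9] and on the stochastic control approach of [3]. Combining finite-order perturbation theory with a restriction to small fields is classical in proofs of ultraviolet stability [4], [6]. Coarse-graining by a Gaussian Markov kernel goes back to Wilson [22]. Testing against a high power of the field, as in Lemma 2.1, is a static and much cruder form of an argument of Mourrat and Weber [15].

## 1.2 Notation

On $\Lambda_\varepsilon$ we write $\int=\varepsilon^3\sum_x$, and $\langle\cdot,\cdot\rangle$ is the corresponding scalar product. The case $\varepsilon=0$ is the continuum. We set $\hat\phi(p)=\int\phi\,e^{-ip\cdot x}$ for $p\in2\pi\mathbb Z^3$ in the Brillouin zone, and $\hat\phi(p)=0$ outside it. Lattice multipliers are defined on that zone and extended periodically.

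The $L^2$ gradient is $\mathrm D$, and $\Delta_G:=\mathrm{Tr}[G\mathrm D^2]$. The total variation norm is $\|\cdot\|_{\mathrm{TV}}$. We write $\mathfrak l_\mu:=1+\log\mu$, and the exponent in $\mathfrak l_\mu^c$ may change from line to line. Implicit constants never depend on $\mu$ or $\varepsilon$. The notation $O(\mu^{-\infty})$ means $O(\mu^{-A})$ for every $A$. In all estimates $\mu$ is taken large and $\varepsilon$ small.

# 2 General theory of coarse-graining

## 2.1 The strategy of the proof

We attach to each scale $\mu$ an explicit probability measure $\pi_\mu$, given by the perturbative effective action restricted to small fields. We show that coarse-graining maps $\pi_{2\mu}$ to $\pi_\mu$, up to a high power of $1/\mu$ in total variation.

Coarse-graining is a Markov kernel, so these errors simply add up. In particular, we never need the true effective action at large fields. The lattice and continuum theories can then be compared at the scale $\mu\asymp\varepsilon^{-1/12}$, where both are explicit up to an arbitrary power of $\varepsilon$.

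## 2.2 Definitions and setting

A *dispersion relation* is an even real trigonometric polynomial $\omega$ on $\mathbb R^3$, positive outside $2\pi\mathbb Z^3$, with $\omega(p)=|p|^2+O(|p|^4)$. Put $K(p):=\varepsilon^{-2}\omega(\varepsilon p)$, and $K(p):=|p|^2$ if $\varepsilon=0$.

Fix a smooth, radial, nonincreasing function $\chi$ that equals $1$ for $|p|\le1/2$ and vanishes exactly for $|p|\ge1$. Let $\chi_\mu:=\chi(\cdot/\mu)$. For $1\le\mu\le1/\varepsilon$ define

$$a_\mu:=\frac{|p|^2}{\chi_\mu|p|^2+(1-\chi_\mu)K},\qquad h_\mu:=\chi_\mu a_\mu.\tag{2.1}$$

Both equal $1$ for $|p|\le\mu/2$. In the continuum $h_\mu=\chi_\mu$. The factor $a_\mu$ is there to make the two flows comparable, see (3.6).

If $\varepsilon>0$, we continue $h_\mu$ affinely in $\mu$ from $h_{1/\varepsilon}$ to $h_{2/\varepsilon}:=1$. Set

$$\Gamma_\mu:=(1-h_\mu)/K,\qquad\dot G_\mu:=-\partial_\mu\Gamma_\mu.$$

For $\mu<1/\varepsilon$ one computes $\dot G_\mu=a_\mu^2\,\partial_\mu\chi_\mu/|p|^2$. In all cases $\dot G_\mu$ is nonnegative and supported where $|p|\asymp\mu$. By Lemma A.1 its kernel satisfies

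$$\|\dot G_\mu\|_{L^1}\lesssim\mu^{-3},\qquad\|\dot G_\mu\|_{L^\infty}\lesssim1.\tag{2.2}$$

A *scale* is a power of two not exceeding $1/\varepsilon$, or the number $2/\varepsilon$. Let $H_\mu$ be the finite-dimensional space of real fields with Fourier support in $\{h_\mu>0\}$. On it define

$$\gamma_\mu(\mathrm d\phi):=\exp\big(-\tfrac12\langle\phi,(K/h_\mu)\phi\rangle\big)\,\mathrm d\phi.$$

This measure is flat in the zero mode and Gaussian in the others.

Let $T_\mu$ be the Markov kernel $\phi\mapsto h_\mu\phi+\zeta_\mu$, where $\zeta_\mu$ is an independent centred Gaussian field of covariance $h_\mu\Gamma_\mu$. It leaves the modes $|p|\le\mu/2$ unchanged.

For scales $\mu'\le\mu/2$ we have $h_\mu=1$ on the support of $h_{\mu'}$, and hence $T_{\mu'}T_\mu=T_{\mu'}$. Gaussian conditioning, mode by mode, gives

$$T_{\mu'}(e^{-U}\gamma_\mu)\propto\mathbb E\big[e^{-U(\cdot+\zeta)}\big]\gamma_{\mu'},\qquad\zeta\sim\mathcal N(0,\Gamma_{\mu'}-\Gamma_\mu).\tag{2.3}$$

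Fix $\kappa\in(0,1/100]$. The sets of *small* and *typical* fields are

$$\mathcal B_\mu:=\{\phi\in H_\mu:\|\phi\|_\infty\le\mu^{1/2+\kappa}\},\qquad\mathcal T_\mu:=\{\phi\in H_\mu:\|\phi\|_\infty\le\mu^{1/2+3\kappa/4}\}.$$

## 2.3 An a priori bound

Fix two smooth odd functions $f_1,\tau_1$ with bounded first and second derivatives, such that:

- $f_1(s)=s^3$ on $[0,1]$, and $s\le f_1(s)<s^3$ for $s>1$;
- $\tau_1(s)=s$ on $[0,2]$, and $0\le\tau_1(s)\le s\wedge3$ for $s\ge0$.

Given $\varrho>0$, put $f(s):=\varrho^3f_1(s/\varrho)$ and $\tau(s):=\varrho\tau_1(s/\varrho)$. Let $\Phi$ be the primitive of $f$ that vanishes at $0$. The *truncation at height $\varrho$* of $U=\frac\lambda4\int\phi^4+W$ is

$$\tilde U(\phi):=\lambda\int\Phi(\phi)+W(\tau\circ\phi).\tag{2.4}$$

It agrees with $U$ when $\|\phi\|_\infty\le\varrho$.

**Lemma 2.1. (a priori bound)** *Let $\mu$ be a scale and $\varrho\asymp\mu^{1/2+\kappa}$. Suppose that $\|\mathrm DW(\phi)\|_\infty\lesssim\mu^{3/2+2\kappa}$ for $\|\phi\|_\infty\le3\varrho$. Then $e^{-\tilde U}\gamma_\mu$ is finite, and its normalisation $\tilde\pi$ satisfies, for every even $r$,*

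$$\|\phi\|_r:=\Big(\int\!\!\int\phi(x)^r\,\mathrm dx\,\mathrm d\tilde\pi\Big)^{1/r}\lesssim_r\mu^{1/2+2\kappa/3}.$$

*In particular $\tilde\pi(\mathcal T_\mu^c)=O(\mu^{-\infty})$.*

**Proof.** Write $R:=\mu^\kappa$. Then

$$\mathrm D\tilde U=\lambda f(\phi)+e(\phi),\qquad|f'|\lesssim\mu R^2,\qquad\|e\|_\infty\lesssim\mu^{3/2}R^2.\tag{2.5}$$

Since $\Phi$ grows quadratically, the mass and all moments are finite. For a polynomial vector field $X$ on $H_\mu$, integration by parts gives

$$\tilde\pi\big(\langle X,(K/h_\mu)\phi+\mathrm D\tilde U\rangle\big)=\tilde\pi(\operatorname{div}X).\tag{2.6}$$

We use two intermediate cutoffs, $\Pi_1:=\chi_{\mu^{3/5}}$ and $\Pi_2:=\chi_{\mu^{2/3}}$. Put

$$y:=\Pi_1\phi,\qquad w:=\phi-y,\qquad u:=\Pi_2\phi=y+\Pi_2w.$$

**High frequencies.** Let $G:=(1-\Pi_1)h_\mu/K$ and take $X=Gw^{r-1}$. A dyadic decomposition and Lemma A.1 give $\|G\|_{L^1}\lesssim\mu^{-6/5}$. Moreover,

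$$\langle X,(K/h_\mu)\phi\rangle=\int w^r,\qquad\operatorname{div}X=(r-1)\sum_pG(p)(1-\Pi_1(p))\int w^{r-2}\lesssim\mu\int w^{r-2}.$$

Hölder's inequality in (2.6) yields $\|w\|_r\lesssim\mu^{1/2}+\mu^{-6/5}\|\mathrm D\tilde U\|_r$. By (2.5),

$$\|w\|_r\lesssim\mu^{1/2}+\mu^{-1/5}R^2\|\phi\|_r.\tag{2.7}$$

Since $\phi=u+(1-\Pi_2)w$, it follows that $\|\phi\|_r\lesssim\|u\|_r+\mu^{1/2}$.

**Low frequencies.** Take $X=\Pi_2u^{r-1}$, so that $\operatorname{div}X\lesssim\mu^2\int u^{r-2}$. Let $\Delta_\varepsilon$ be the nearest-neighbour Laplacian, or the usual one if $\varepsilon=0$. Then $\langle u^{r-1},-\Delta_\varepsilon u\rangle\ge0$. The multiplier $(K+\Delta_\varepsilon)\Pi_2$ has $L^1$ norm $\lesssim\varepsilon^2\mu^{8/3}\lesssim\mu$. Thus (2.6) gives

$$\tilde\pi\big(\langle u^{r-1},\Pi_2f(\phi)\rangle\big)\lesssim\mu^2\|u\|_r^{r-2}+\big(\mu\|\phi\|_r+\mu^{3/2}R^2\big)\|u\|_r^{r-1}.\tag{2.8}$$

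Now write

$$\Pi_2f(\phi)-f(u)=\Pi_2\big(f(\phi)-f(y)\big)+(\Pi_2-1)f(y)+\big(f(y)-f(u)\big).$$

The first and last terms have norm $\lesssim\mu R^2\|w\|_r$. For the middle term, note that $\|y(\cdot-z)-y\|_r\lesssim\mu^{3/5}|z|\,\|\phi\|_r$. The kernel of $\Pi_2$ has integral one and first absolute moment $\lesssim\mu^{-2/3}$. So the middle term has norm $\lesssim\mu R^2\mu^{-1/15}\|\phi\|_r$.

By (2.7) and $\kappa\le1/100$, the three terms together are $\lesssim\mu\|\phi\|_r+\mu^{3/2}R^2$. Hence (2.8) also holds with $f(u)$ in place of $\Pi_2f(\phi)$.

Let $\theta:=\mu^{1/2}R^{2/3}\le\varrho$. Pointwise we have $u^{r-1}f(u)\ge\theta^2(u^r-\theta^r)$. If $\|u\|_r\ge2\theta$, dividing by $\|u\|_r^r$ therefore gives

$$\theta^2\lesssim\mu+\theta^3/\|u\|_r.$$

As $\mu=o(\theta^2)$, we conclude that $\|u\|_r\lesssim\theta$, and so $\|\phi\|_r\lesssim\theta$.

The last claim follows from Markov's inequality and Bernstein's inequality $\|\phi\|_\infty\lesssim\mu^{3/r}\|\phi\|_{L^r}$ on $H_\mu$. □

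No renormalisation was needed here. A mass term of size $\mu$, of either sign, is absorbed in $W$.

## 2.4 Approximate solutions and the Itô correction

The defect of a family $(U_s)$ in the Polchinski equation is

$$\mathscr E_s[U]:=\partial_sU_s+\tfrac12\Delta_{\dot G_s}U_s-\tfrac12\langle\mathrm DU_s,\dot G_s\mathrm DU_s\rangle.$$

**Definition 2.2.** Let $\mu$ and $\mu'\in[\mu/4,\mu/2]$ be scales. Let $U_s=\frac\lambda4\int\phi^4+W_s$, $s\in[\mu',\mu]$, be polynomial functionals on $L^\infty(\Lambda_\varepsilon)$, continuous and piecewise $C^1$ in $s$. We call $U$ an *approximate solution of accuracy $\eta$* if the following hold.

1. For $\|\phi\|_\infty\le3\mu^{1/2+\kappa}$ we have $\|\mathrm DW_s\|_\infty\lesssim\mu^{3/2+2\kappa}$. On the same set, $\partial_sW_s$ and the bilinear form $\mathrm D^2W_s$ on $L^\infty$ are bounded by a power of $\mu$.
2. For $\phi\in\mathcal B_\mu$ we have $|\mathscr E_s[U](\phi)-\mathscr E_s[U](0)|\lesssim\eta/\mu$.

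For $s\in\{\mu',\mu\}$, its *small field measure* is the probability measure $\pi_s\propto\mathbb 1_{\mathcal B_s}e^{-U_s}\gamma_s$.

**Proposition 2.3. (one step)** *For an approximate solution of accuracy $\eta$,*

$$\|T_{\mu'}\pi_\mu-\pi_{\mu'}\|_{\mathrm{TV}}\lesssim\eta+O(\mu^{-\infty}).$$

*Moreover, $\pi_s(\mathcal T_s^c)=O(\mu^{-\infty})$ for $s\in\{\mu',\mu\}$.*

**Proof.** Truncate every $U_s$ at height $\varrho=\mu^{1/2+\kappa}$. Lemma 2.1 applies to $\tilde\pi_s\propto e^{-\tilde U_s}\gamma_s$ at both endpoints. Since $\pi_s=\tilde\pi_s(\,\cdot\,|\mathcal B_s)$, this gives the last claim and $\|\pi_s-\tilde\pi_s\|_{\mathrm{TV}}=O(\mu^{-\infty})$.

**The exact flow.** Define $\bar U_s$ by

$$e^{-\bar U_s(\phi)}=\mathbb E\,e^{-\tilde U_\mu(\phi+\zeta)},\qquad\zeta\sim\mathcal N(0,\Gamma),\qquad\Gamma:=\Gamma_s-\Gamma_\mu.$$

Then $\mathscr E[\bar U]=0$, and $T_{\mu'}\tilde\pi_\mu\propto e^{-\bar U_{\mu'}}\gamma_{\mu'}$ by (2.3).

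Let $\mathbb E'$ be the expectation tilted by $e^{-\tilde U_\mu(\phi+\zeta)}$. Gaussian integration by parts gives

$$\mathbb E'\zeta(x)^2=\mathbb E\zeta(x)^2-\mathbb E'\big[\zeta(x)\,(\Gamma\mathrm D\tilde U_\mu(\phi+\zeta))(x)\big].$$

Put $v^2:=\sup_x\mathbb E'\zeta(x)^2$. By (2.2) and (2.5),

$$v^2\lesssim\mu+v\mu^{-1+2\kappa}(\mu^{1/2}+\|\phi\|_\infty+v),$$

so $v\lesssim\mu^{1/2}+\|\phi\|_\infty$. Since $\mathrm D\bar U_s(\phi)=\mathbb E'\mathrm D\tilde U_\mu(\phi+\zeta)$, we obtain

$$\|\mathrm D\bar U_s(\phi)\|_\infty+\|\mathrm D\tilde U_s(\phi)\|_\infty\lesssim\mu^{1+2\kappa}(\mu^{1/2}+\|\phi\|_\infty).\tag{2.9}$$

**The Itô correction.** Put $g_s:=\frac12(\mathrm D\bar U_s+\mathrm D\tilde U_s)$. The difference $\bar U_s-\tilde U_s$ vanishes at $s=\mu$ and solves the linear equation

$$\big(\partial_s+\tfrac12\Delta_{\dot G_s}-\langle\dot G_sg_s,\mathrm D\rangle\big)(\bar U_s-\tilde U_s)=-\mathscr E_s[\tilde U].$$

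Let $B$ be the Gaussian martingale in $H_\mu$ with covariance rate $\dot G_s$ and $B_{\mu'}=0$. Solve $\mathrm dX_s=-\dot G_sg_s(X_s)\mathrm ds+\mathrm dB_s$ with $X_{\mu'}=\phi$. The drift is smooth in the field and of linear growth, so Itô's formula gives

$$\bar U_{\mu'}(\phi)-\tilde U_{\mu'}(\phi)=\mathbb E\int_{\mu'}^\mu\mathscr E_s[\tilde U](X_s)\,\mathrm ds.\tag{2.10}$$

Let $\phi\in\mathcal B_{\mu'}$, so that $\|\phi\|_\infty\le2^{-1/2}\varrho$. By (2.2), (2.9) and Grönwall's lemma,

$$\sup_s\|X_s-\phi\|_\infty\le2\sup_s\|B_s\|_\infty+O(1).$$

By Doob's and Bernstein's inequalities, the right-hand side has $L^r$ norm $\lesssim\mu^{1/2+3/r}$ for every $r\geq2$. Hence $X$ leaves $\mathcal B_\mu$ with probability $O(\mu^{-\infty})$.

On $\mathcal B_\mu$ we have $\mathscr E[\tilde U]=\mathscr E[U]$. Everywhere, condition 1 gives $|\mathscr E_s[\tilde U](\psi)|\lesssim\mu^C(1+\|\psi\|_\infty)^2$. By (2.10), $\bar U_{\mu'}-U_{\mu'}$ is therefore constant on $\mathcal B_{\mu'}$ up to $O(\eta)+O(\mu^{-\infty})$.

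It remains to see that $T_{\mu'}\tilde\pi_\mu$ gives mass $1-O(\mu^{-\infty})$ to $\mathcal B_{\mu'}$. This holds because $\tilde\pi_\mu$ is concentrated on $\mathcal T_\mu$, the multiplier $h_{\mu'}$ is bounded on $L^\infty$, and $\zeta_{\mu'}$ has pointwise variance $\lesssim\mu$. □

**Remark 2.4.** Our approximate solutions will satisfy Definition 2.2 for all sufficiently small $\kappa$. Iterating the last claim of the proposition then shows that decreasing $\kappa$ changes $\pi_\mu$ only by $O(\mu^{-\infty})$.

# 3 The Polchinski equation of $\Phi^4_3$

## 3.1 The hierarchy of kernels

We represent even translation invariant polynomials, modulo constants, by symmetric kernels:

$$U(\phi)=\sum_{n\ge2}\ \sum_{p_1+\dots+p_n=0}U_n(p)\prod_{i=1}^n\hat\phi(p_i).$$

On the lattice the kernels are periodic, and momentum is conserved modulo $2\pi/\varepsilon$. In infinite volume the Polchinski equation reads

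$$\begin{aligned}\partial_\mu U_n(p)={}&-\binom{n+2}2\int\dot G_\mu(q)\,U_{n+2}(p,q,-q)\frac{\mathrm dq}{(2\pi)^3}\\&+\frac12\sum_{n'+n''=n+2}n'n''\,\mathrm{Sym}\big[U_{n'}(p',-\bar p)\,\dot G_\mu(\bar p)\,U_{n''}(p'',\bar p)\big].\end{aligned}\tag{3.1}$$

Here $p=(p',p'')$, and $\bar p$ is the sum of the entries of $p'$. For a graded series without a term of order zero, this system is triangular. One solves it by increasing the order and, within each order, decreasing $n$. We use these infinite volume kernels on the torus too, and count the discrepancy as part of the defect.

A function is *log-homogeneous of degree $d\in\mathbb Z$* if it is a finite sum

$$v(\mu,p)=\mu^d\sum_{j\ge0}(\log\mu)^jv_j(p/\mu)$$

with smooth $v_j$. Its *finite part* $\operatorname{fp}v$ is the term of degree $d$ in the Taylor series of $v_0$ at zero. It vanishes if $d<0$.

## 3.2 The continuum flow

Complete a sequence $(L_k)_{k\ge1}$ as in the introduction by

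$$L_0:=\frac\lambda4\int\phi^4+\frac{M^2}2\int\phi^2.$$

For $\ell,k\ge0$, let $L^{[\ell,k]}$ be the part of $L_k$ of dimension $3-\ell+k$. One should think of $\ell$ as the order in the superrenormalisable couplings, with $\lambda$ of order one and $M^2$ of order two.

**Lemma 3.4 below will bound the functionals defined by the next statement.**

**Lemma 3.1. (minimal subtraction)** *Let $\varepsilon=0$. There is a unique bigraded solution $(V^{[\ell,k]})_{\ell,k\ge0}$ of (3.1) with the following properties:*

- *$V^{[0,0]}=0$, and each $V^{[\ell,k]}$ is a polynomial in $\phi$;*
- *the kernel $V_n^{[\ell,k]}$ is log-homogeneous of degree $3-n/2-\ell+k$;*
- *$\operatorname{fp}V^{[\ell,k]}=L^{[\ell,k]}$.*

*Only $n\le8(\ell+k)$ occur. Moreover, $V^{[\ell,k]}$ is a polynomial in the coefficients of $L_1,\dots,L_k$, homogeneous of degree $k$ if $L_j$ has weight $j$.*

**Proof.** The multiplier $\dot G_\mu$ is homogeneous of degree $-3$ in $(\mu,p)$. By induction, $\mu$ times the right-hand side of (3.1) at index $(\ell,k,n)$ is log-homogeneous of the stated degree. By Lemma A.2 it has a unique log-homogeneous primitive with the prescribed finite part.

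The functional $L^{[\ell,k]}$ has degree at most $6+2k\le8(\ell+k)$. Both this bound and the homogeneity in $L$ are preserved by (3.1). □

We write $V^{[\ell,k]}[L]$ when the dependence on $L$ matters.

## 3.3 The lattice flow

Let $\psi:=\varepsilon^{1/2}\phi$ be the field in lattice units. A *lattice action* is a functional $\frac12\langle\phi,K\phi\rangle+\sum_{\ell=1}^{\ell_0}U^{[\ell]}$, with any dispersion relation $\omega$, where

$$U^{[1]}=\frac\lambda4\int\Big(\phi^4-\frac{6c_\omega}\varepsilon\phi^2\Big),\qquad U^{[\ell]}=\varepsilon^\ell\sum_{x\in\Lambda_\varepsilon}w_\ell\big(\log\varepsilon;\psi(x+\varepsilon\,\cdot)\big)\quad(\ell\ge2).\tag{3.2}$$

Here $w_\ell$ is a polynomial in $\log\varepsilon$ and in finitely many values of $\psi$, even in $\psi$. The action (1.2) is of this form, with $\ell_0=2$. Let $\bar n\ge4$ bound the degree in the field.

Let $U^{[\ell]}_\mu$, $\ell\ge1$, be the graded solution of (3.1) with value (3.2) at $\mu=2/\varepsilon$. It has degree at most $\bar n\ell$. By scaling,

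$$U^{[\ell]}_{\mu,n}(p)=\varepsilon^{\ell-3+n/2}\,u_n^{[\ell]}(\varepsilon\mu,\varepsilon p).\tag{3.3}$$

The function $u^{[\ell]}_n(t,p)$ is smooth and periodic in $p$, locally uniformly in $t\in(0,2]$. It depends on $\varepsilon$ only polynomially through $\log\varepsilon$. The first order is explicit:

$$U^{[1]}_\mu=\frac\lambda4\int\phi^4+\frac{\mathfrak t_\mu}2\int\phi^2,\qquad\mathfrak t_\mu:=-3\lambda\int\frac{h_\mu(q)}{K(q)}\frac{\mathrm dq}{(2\pi)^3}.\tag{3.4}$$

To compare with the continuum, we move the difference $\Theta:=K-|p|^2$ of the kinetic terms into the potential. For small $\varepsilon\mu$ put

$$V_\mu^{\varepsilon,[0]}(\phi):=\tfrac12\langle\phi,\Theta a_\mu\phi\rangle,\qquad V^{\varepsilon,[\ell]}_\mu(\phi):=U_\mu^{[\ell]}(a_\mu\phi)\quad(\ell\ge1).\tag{3.5}$$

Let $\dot G^0_\mu=\partial_\mu\chi_\mu/|p|^2$ be the continuum covariance rate. From (2.1) one checks that

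$$\partial_\mu a_\mu=\Theta a_\mu^2\dot G_\mu^0,\qquad\dot G_\mu=a_\mu^2\dot G^0_\mu,\qquad a_\mu^2\frac K{h_\mu}=\frac{|p|^2}{\chi_\mu}+\Theta a_\mu.\tag{3.6}$$

The first two identities imply that $V^\varepsilon$ solves the *continuum* hierarchy wherever $|p_i|\lesssim\mu\ll1/\varepsilon$. Indeed, the first gives $\partial_\mu(\Theta a_\mu)=(\Theta a_\mu)^2\dot G_\mu^0$, which is the equation at order zero. It also shows that differentiating $a_\mu$ in (3.5) produces the cross term between $V^{\varepsilon,[0]}$ and $V^{\varepsilon,[\ell]}$. The second identity matches the remaining terms.

**Proposition 3.2. (the effective Lagrangian)** *For every lattice action there is a sequence $L=(L_k)_{k\geq0}$, with coefficients polynomial in $\log\varepsilon$ and with the cubic symmetries of the action, such that*

$$\Big|\partial_p^\beta\Big(V^{\varepsilon,[\ell]}_{\mu,n}-\sum_{k<N}\varepsilon^kV^{[\ell,k]}_{\mu,n}[L]\Big)\Big|\lesssim\mu^{3-n/2-\ell-|\beta|}(\varepsilon\mu)^{N-1/2}|\log\varepsilon|^c\tag{3.7}$$

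*for all $\ell,n,N,\beta$, whenever $|p_i|\lesssim\mu$ and $\varepsilon\mu$ is small. The series $\sum_k\varepsilon^kL^{[0,k]}$ is the Taylor series of $\frac12\langle\phi,\Theta\phi\rangle$, and $L^{[1,k]}=0$ for $k\ge1$.*

**Proof.** We work in lattice units and regard the $\log\varepsilon$ in (3.2) as a parameter. We claim that $u_n^{[\ell]}$ has an expansion as $t\to0$, in the sense of Appendix A, with degrees $3-n/2-\ell+k$, $k\ge0$.

Taylor expansion of $\omega$ gives expansions of $a_t$, $\dot G_t$ and $\Theta a_t$ starting at degrees $0$, $-3$ and $4$, respectively. For $\ell=1$ the claim follows from (3.4), since $\mathfrak t$ has degrees $1,3,5,\dots$

Let $\ell\ge2$, and assume the claim for all earlier indices. For small $t$ and $|p_i|\lesssim t$, no periodic image contributes to (3.1). Thus $t\partial_tu_n^{[\ell]}$ has an expansion starting at degree $3-n/2-\ell$. This degree is nonpositive, so Lemma A.3 proves the claim.

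The kernels of (3.5) therefore have expansions with the same degrees, and these may be differentiated termwise in $t$. Their terms solve the bigraded continuum hierarchy, and the term of index $(0,0)$ vanishes.

Return to physical units by (3.3). The term of index $(\ell,k)$ becomes $\varepsilon^k$ times a log-homogeneous function of $(\mu,p)$. Its coefficients are polynomial in $\log\varepsilon$, because $\log t=\log\mu+\log\varepsilon$. Define $L^{[\ell,k]}$ as its finite part. The uniqueness in Lemma 3.1 identifies the term with $\varepsilon^kV^{[\ell,k]}[L]$, and the remainder bound becomes (3.7). Every step respects the cubic symmetries.

Finally, $a_\mu=1$ near $p=0$, so it does not affect finite parts. The last two assertions then follow from (3.5) and (3.4). □

We call the action *renormalised* if the coefficient $M^2$ in $L_0$ does not depend on $\log\varepsilon$. In that case

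$$|\partial^\beta_pU^{[\ell]}_{\mu,n}|\lesssim\mu^{3-n/2-\ell-|\beta|}\,\mathfrak l_\mu^c,\qquad1\le\mu\le2/\varepsilon,\quad|p_i|\lesssim\mu.\tag{3.8}$$

For small $\varepsilon\mu$ this follows from (3.7) with $N=1$, using $|\log\varepsilon|\le|\log\varepsilon\mu|+\log\mu$. For the other values of $\varepsilon\mu$ it follows from (3.3).

**Lemma 3.3.** *The action (1.2) is renormalised, and $V^{[2,0]}_{\mu,2}(0)=\frac12(M^2+\alpha\lambda^2\log\mu)$.*

**Proof.** The solution of (3.1) is the cumulant expansion of $-\log\mathbb Ee^{-U(\phi+\zeta)}$, where $\zeta$ has the infinite volume covariance $\Gamma_\mu$. Let $I_j$ be the integral of the $j$-th power of the kernel of $\Gamma_\mu$. Put $\tilde m^2:=m^2+\alpha\lambda^2\log(1/\varepsilon)$.

The symbol of $\Gamma_\mu$ vanishes at zero momentum. For constant $\phi$, Wick's theorem therefore gives, per unit volume,

$$U^{[2]}_\mu=\tfrac12\big(\tilde m^2-6\lambda^2I_3-3\lambda\mathfrak t_\mu I_2\big)\phi^2-\tfrac94\lambda^2I_2\,\phi^4.\tag{3.9}$$

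Here $\mathfrak t_\mu I_2=O(1)$. In lattice units, the standard asymptotics of the lattice Green function show that the kernel of $\Gamma_t$ equals $(4\pi|x|)^{-1}+O(|x|^{-2}+t)$ for $1\le|x|\le1/t$. For larger $|x|$ it is $O(t^{-1}|x|^{-2})$. Hence $6I_3=\alpha\log(1/\varepsilon\mu)+O(1)$, and $\log\varepsilon$ cancels from the leading term. □

## 3.4 Accuracy of the truncated series

**Lemma 3.4.** *Let $\kappa\bar n\le1/4$ and $\ell^*>4$. Put $\eta_\mu:=\mu^{3-3\ell^*/4}$.*

1. *For a renormalised lattice action, $\sum_{\ell\le\ell^*}U_s^{[\ell]}$ is an approximate solution of accuracy $\eta_\mu$.*
2. *For $\varepsilon=0$ and real $|z|\lesssim\mu^{-6}$, the family $\sum_{\ell\le\ell^*}\sum_{k<N}z^kV_s^{[\ell,k]}$ is an approximate solution of accuracy $\eta_\mu+(|z|\mu^5)^N$. This is uniform for $L_1,\dots,L_{N-1}$ in bounded sets.*

**Proof.** We keep the term $\frac\lambda4\int\phi^4$ as it is. We extend the other terms from $H_\mu$ to $L^\infty$ by inserting $\chi_{2\mu}(p_i)$ on each leg; when $\mu=2/\varepsilon$ no insertion is needed. This does not change the defect on $H_\mu$.

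By Lemma A.1, a term of degree $n$ and index $(\ell,k)$ satisfies

$$|V^{[\ell,k]}_n(\phi)|+\mu^{1/2+\kappa}\|\mathrm DV_n^{[\ell,k]}(\phi)\|_\infty\lesssim\mu^{3-\ell+k+n\kappa}\mathfrak l_\mu^c\le\mu^{3-3\ell/4+5k/4}\mathfrak l_\mu^c\tag{3.10}$$

for $\|\phi\|_\infty\lesssim\mu^{1/2+\kappa}$. By (3.8), the same holds for $U^{[\ell]}_n$ with $k=0$.

The quadratic term of order one has gradient $O(\mu^{3/2+\kappa})$. Terms with $k=0$ and $\ell\ge2$ have gradient $O(\mu\mathfrak l_\mu^c)$. For $k\ge1$ the bound (3.10) is $O(\mu^{5k})$, which is compensated by $z^k$. Lemma A.1 and (3.1) also give polynomial bounds on the second derivative and the $s$-derivative. This proves condition 1.

The defect has two sources. First, the loop integral in (3.1) is replaced by a sum over torus momenta. This costs $O(\mu^{-\infty})$, by Lemma A.1.

Second, the bilinear terms of total index $(\ell,k)$ with $\ell>\ell^*$ or $k\ge N$ are not cancelled. By (2.2) and (3.10), each is $\lesssim\mu^{-1}\mu^{3-3\ell/4+5k/4}|z|^k\mathfrak l_\mu^c$. This proves condition 2. □

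# 4 The continuum theory and its observables

In this section $\varepsilon=0$ and $\mu$ is dyadic. Let $\pi^z_\mu$ be the small field measure of the family in Lemma 3.4(2), and put $\pi_\mu:=\pi_\mu^0$.

**Proposition 4.1.** *There is a probability measure $\nu$ on $\mathcal D'(\Lambda_0)$, determined by $L_0$, such that $\|T_\mu\nu-\pi_\mu\|_{\mathrm{TV}}\lesssim\eta_\mu$ for every $\ell^*>4$.*

**Proof.** Markov kernels contract total variation. By Proposition 2.3, the measures $T_\mu\pi_{\mu''}$ therefore converge as $\mu''\to\infty$, to a limit within $O(\eta_\mu)$ of $\pi_\mu$. The limit does not depend on $\ell^*$, by (3.10), or on $\kappa$, by Remark 2.4.

The limits are consistent under the kernels $T_\mu$. Since $T_\mu$ preserves the modes $|p|\le\mu/2$, they define a law $\nu$ for all Fourier coefficients. Since $T_\mu$ reads only the modes $|p|<\mu$, the limit at scale $\mu$ equals $T_\mu\nu$. By the Borel–Cantelli lemma, the coefficients grow at most polynomially almost surely. □

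Let $\varphi$ have law $\nu$, and put $\varphi_\mu:=\chi_\mu\varphi+\zeta_\mu$ with independent noises. Then $\varphi_\mu=\chi_\mu\varphi_{2\mu}+\zeta_\mu$, so $(\varphi_\mu)$ is a Markov chain. Let $(\mathscr F_\mu)$ be its filtration in increasing $\mu$. Since $\ell^*$ is arbitrary,

$$\mathbb P(\varphi_\mu\notin\mathcal B_\mu)=O(\mu^{-\infty}),\qquad\big\|\,\|\varphi_\mu\|_\infty\big\|_{L^r}\lesssim_r\mu.\tag{4.1}$$

The second bound follows by applying the first at all scales $\mu''\ge2\mu$.

Put $Y^{(k)}_\mu:=\sum_{\ell\le\ell^*}V_\mu^{[\ell,k]}(\varphi_\mu)$. We define the *germs* $q_\mu^{(k)}$ by the identity of formal power series

$$\sum_{k\ge0}z^kq^{(k)}_\mu=\frac{\exp\big(-\sum_{k\ge1}z^kY_\mu^{(k)}\big)}{\mathbb E\exp\big(-\sum_{k\ge1}z^kY^{(k)}_\mu\big)}.\tag{4.2}$$

The next estimate is a dyadic form of the coherence condition of [10].

**Proposition 4.2. (coherence and reconstruction)** *Given $k$ and $A>0$, for all sufficiently large $\ell^*$ we have*

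$$\big\|\mathbb E[q^{(k)}_{2\mu}|\mathscr F_\mu]-q^{(k)}_\mu\big\|_{L^2}\lesssim\mu^{-A}.\tag{4.3}$$

*Consequently the limits $\mathfrak D_\mu^{(k)}:=\lim_{\mu''\to\infty}\mathbb E[q^{(k)}_{\mu''}|\mathscr F_\mu]$ exist in $L^2$ and form a martingale. The variable $\mathfrak D^{(k)}_\mu$ is a function of $\varphi_\mu$ and does not depend on $\ell^*$. It satisfies*

$$\|\mathfrak D_\mu^{(k)}-q_\mu^{(k)}\|_{L^2}\lesssim\mu^{-A},\qquad\|\mathfrak D^{(k)}_\mu\|_{L^2}\lesssim\mu^{5k}.\tag{4.4}$$

*The estimates are uniform for $L_1,\dots,L_k$ in bounded sets.*

**Proof.** By (3.10), $|Y^{(j)}_\mu|\lesssim\mu^{5j}$ on $\mathcal B_\mu$ for $j\ge1$. By (4.1), the complement of $\mathcal B_\mu$ contributes $O(\mu^{-\infty})$ to every moment. In particular $\|q^{(j)}_\mu\|_{L^r}\lesssim\mu^{5j}$ for all $r$.

Let $|z|\le\mu^{-6}$. The measure $\pi^z_\mu$ is $\pi_\mu$ reweighted by $\exp(-\sum_{1\le j<N}z^jY_\mu^{(j)})$, and this weight is close to one on $\mathcal B_\mu$. Replace $\pi_\mu$ by $\mathbb 1_{\mathcal B_\mu}T_\mu\nu$, expand in $z\mu^5$, and remove the indicators. This gives

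$$\Big\|\pi_\mu^z-\sum_{j<N}z^jq_\mu^{(j)}\,T_\mu\nu\Big\|_{\mathrm{TV}}\lesssim\eta_\mu+(|z|\mu^5)^N.\tag{4.5}$$

Use (4.5) at the scales $\mu$ and $2\mu$, and apply Proposition 2.3 to $\pi^z$. We find

$$\Big\|\sum_{j<N}z^j\big(\mathbb E[q^{(j)}_{2\mu}|\mathscr F_\mu]-q_\mu^{(j)}\big)\Big\|_{L^1}\lesssim\eta_\mu+(|z|\mu^5)^N.$$

Take $N=k+1$ and let $z$ range over $[-z_0,z_0]$. By Lagrange interpolation, the coefficient of $z^k$ has $L^1$ norm

$$\lesssim z_0^{-k}\eta_\mu+z_0\mu^{5(k+1)}.$$

Choose first $z_0$ as a large negative power of $\mu$, and then $\ell^*$ large. This makes the bound smaller than any prescribed power of $1/\mu$. Interpolation with the $L^3$ bound $\mu^{5k}$ gives (4.3).

Summing (4.3) over dyadic scales gives the limit, the martingale property and (4.4). Increasing $\ell^*$ changes $q_\mu^{(k)}$ by $O(\mu^{5k}\eta_\mu)$ in $L^2$, so it does not change the limit. □

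This defines the numbers $\langle F\rangle_L^{(k)}$ of the introduction, because $F\in\mathcal O_{P,b}$ is $\mathscr F_\mu$-measurable for $\mu\ge2P$. The martingale $\mathfrak D^{(k)}$ inherits from Lemma 3.1 its polynomial and homogeneous dependence on $L$. For coefficients polynomial in $\log\varepsilon$, taking $\mu\asymp P$ in (4.1) and (4.4) gives

$$|\langle F\rangle^{(k)}_L|\lesssim P^C|\log\varepsilon|^c.\tag{4.6}$$

**Remark 4.3.** At first order, $\langle F\rangle^{(1)}_L=-\lim_\mu\operatorname{Cov}(F,Y_\mu^{(1)})$. This is a connected correlation with one renormalised insertion of $L_1$. At higher orders, the nonlinearity of (3.1) supplies the contact terms needed for multiple insertions.

# 5 Symanzik expansion, improved actions

Consider a renormalised lattice action, with its sequence $L$ from Proposition 3.2. Choose $\kappa$ with $\kappa\bar n\le1/4$. Let $\tilde\nu_\varepsilon$ be the Gibbs measure obtained by truncating the potential as in (2.4), at height $\varrho=(2/\varepsilon)^{1/2+\kappa}$.

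**Proposition 5.1.** *The estimate (1.3) holds with $\tilde\nu_\varepsilon$ in place of $\nu_\varepsilon$.*

**Proof.** Let $\mu$ be the dyadic number in $(\varepsilon^{-1/12}/2,\varepsilon^{-1/12}]$. Let $\pi_\mu^{\mathrm{lat}}$ be the small field measure of the family in Lemma 3.4(1).

By Lemma 2.1, $\tilde\nu_\varepsilon$ is within $O(\varepsilon^A)$ of $\pi^{\mathrm{lat}}_{2/\varepsilon}$ for every $A$. Apply Proposition 2.3 from $2/\varepsilon$ to the largest dyadic scale, and then along the dyadic scales. This gives

$$\|T_\mu\tilde\nu_\varepsilon-\pi_\mu^{\mathrm{lat}}\|_{\mathrm{TV}}\lesssim\eta_\mu.\tag{5.1}$$

**Comparison at the scale $\mu$.** Identify the lattice and continuum spaces $H_\mu$ through Fourier coefficients. Their supremum norms are comparable, and $a_\mu^{\pm1}$ is bounded in them.

Let $\pi'$ be the image of $\pi_\mu^{\mathrm{lat}}$ under $a_\mu^{-1}$. This map does not change the modes $|p|\le\mu/2$. By the last identity in (3.6), on its support $\pi'$ has density proportional to $\exp(-\sum_{\ell\le\ell^*}V_\mu^{\varepsilon,[\ell]})$ with respect to the continuum measure $\gamma_\mu$.

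Put $z:=\varepsilon^{1/2}\le\mu^{-6}$ and $L_k':=\varepsilon^{k/2}L_k$. Each $L'_k$ has bounded coefficients, and $z^kV^{[\ell,k]}[L']=\varepsilon^kV^{[\ell,k]}[L]$. Form $\pi_\mu^z$ from $L'$, using the orders $k<N'$.

By the last claim of Proposition 2.3, both $\pi'$ and $\pi^z_\mu$ give mass $1-O(\mu^{-\infty})$ to the intersection of their supports. On that intersection, (3.7) and Lemma A.1 show that their potentials differ by

$$O\big(\mu^{3+2\kappa}(\varepsilon\mu)^{N'-1/2}|\log\varepsilon|^c\big)=O(\mu^{-N'}).$$

Combine this with (5.1), (4.5) and (4.4). Given $A$, choose $N'>N$ large and then $\ell^*$ large. For every bounded function $F$ of the modes $|p|\le\mu/2$ we obtain

$$\Big|\tilde\nu_\varepsilon(F)-\mathbb E\Big[F\sum_{k<N'}\varepsilon^k\mathfrak D_\mu^{(k)}\Big]\Big|\lesssim\varepsilon^A\|F\|_\infty.\tag{5.2}$$

**Unbounded observables.** Let $F\in\mathcal O_{P,b}$ with $P\le\mu/2$. By Lemma 2.1 and (4.1), its $L^4$ norms under $\tilde\nu_\varepsilon$ and $\nu$ are $\lesssim(P^3/\varepsilon)^b$. By (4.4) applied to $L'$, the sum in (5.2) is bounded in $L^2$.

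Apply the Cauchy–Schwarz inequality to the variation of the signed measure in (5.2). It bounds the left-hand side by $C\varepsilon^{A/2}(P^3/\varepsilon)^b$. Taking $A$ large and discarding the terms $N<k<N'$ by (4.6) proves (1.3).

If $P>\mu/2$, then $\varepsilon^{-1}\lesssim P^{12}$. In this case (1.3) follows directly from Lemma 2.1 and (4.6), after increasing $C$. □

It remains to remove the truncation.

**Lemma 5.2.** *Let $\nu'\propto e^{-Z}\tilde\nu_\varepsilon$ be a probability measure. Suppose that $Z\ge0$ everywhere and $Z\lesssim\varepsilon^A$ on $\mathcal T_{2/\varepsilon}$, with $A>0$. Then $|\nu'(F)-\tilde\nu_\varepsilon(F)|\lesssim\varepsilon^A(P^3/\varepsilon)^b$ for $F\in\mathcal O_{P,b}$.*

**Proof.** By Lemma 2.1, $\|e^{-Z}-1\|_{L^2(\tilde\nu_\varepsilon)}\lesssim\varepsilon^A$. The same bound holds for the normalised density, and the Cauchy–Schwarz inequality concludes. □

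**Proof. (of Theorem 1.1)** By Lemma 3.3, Proposition 5.1 applies to (1.2). We have $\nu_\varepsilon\propto e^{-Z}\tilde\nu_\varepsilon$ with $Z=U-\tilde U$, and $Z$ vanishes on $\mathcal T_{2/\varepsilon}$.

The choice of $f_1$ gives $s^4/4-\Phi(s)\ge cs^4\mathbb 1_{|s|>2\varrho}$ for some $c>0$. Truncation changes the mass term by at most $C\varepsilon^{-1}s^2\mathbb 1_{|s|>2\varrho}$. Since $\varepsilon^{-1}=o(\varrho^2)$, it follows that $Z\ge0$. Lemma 5.2 now gives (1.3).

The case $N=0$ identifies the measure of Proposition 4.1 with the limit of $\nu_\varepsilon$. □

**Proof. (of Theorem 1.2)** We construct a lattice action with the same $L_0$ as (1.2) and with $L_1=\dots=L_N=0$.

**The kinetic term.** In the variable $s_i=2-2\cos p_i$, the power series of $p_i^2=4\arcsin^2(\sqrt{s_i}/2)$ has positive coefficients. Truncating it and summing over $i$ gives a dispersion relation with $\omega(p)=|p|^2+O(|p|^{N+3})$. By Proposition 3.2, $L^{[0,k]}=L^{[1,k]}=0$ for $1\le k\le N$.

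**The higher orders.** Let $\ell\ge2$. Add to $U^{[\ell]}$ a term of degree $n$ with symbol $w$ in lattice units. By (3.1), this adds $w$ to $u_n^{[\ell]}$. It changes no kernel of lower order, and no kernel of order $\ell$ with more than $n$ legs. The $n$-linear part of $L^{[\ell,k]}$ thus changes by the Taylor term of $w$ of degree $3-n/2-\ell+k$.

Any finite Taylor jet can be realised by a finite difference expression. To do so, replace each momentum component $p$ by a truncation of the series $\arcsin(\sin p)$ in powers of $\sin p$. This preserves reality and the symmetries.

Only the finitely many pairs with $n/2+\ell\le N+3$ contribute to $L_0,\dots,L_N$. We treat them with $\ell$ increasing and, for each $\ell$, with $n$ decreasing. At each step we choose $w$, polynomial in $\log\varepsilon$, to cancel the terms with $1\le k\le N$. At $(\ell,n)=(2,2)$ we also set $M^2$ to its value for (1.2).

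The resulting action is renormalised and has $\mathfrak D^{(1)}=\dots=\mathfrak D^{(N)}=0$. So Proposition 5.1 proves the required estimate for $\tilde\nu_\varepsilon$.

**Stability.** The polynomial just constructed need not be bounded below. We define $\nu_\varepsilon^{\mathrm{imp}}$ by adding to it the term

$$Z_J:=\sum_{x\in\Lambda_\varepsilon}\big(\varepsilon^{7\kappa/8}\psi(x)\big)^{2J}.$$

Since the action has finite range,

$$U-\tilde U\ge-C\sum_{x:\,|\phi(x)|>2\varrho}|\psi(x)|^{\bar n}.$$

At such a site $|\psi(x)|\ge\varepsilon^{-\kappa}$. For $J>4\bar n$, the corresponding term of $Z_J$ is at least $\varepsilon^{\bar n\kappa-J\kappa/4}|\psi(x)|^{\bar n}$, with a diverging prefactor. Hence $Z:=U-\tilde U+Z_J\ge0$.

On $\mathcal T_{2/\varepsilon}$ we have $Z=Z_J\lesssim\varepsilon^{J\kappa/4-3}$. Lemma 5.2 with $J$ large finishes the proof. □

**Remark 5.3.** To remove $L_1$ alone, one can keep the nearest-neighbour kinetic term. It suffices to replace the quartic coupling by $\lambda+9\xi\lambda^2\varepsilon$ and to adjust the mass. The proof of Theorem 1.1 applies to this action as well, because the added quartic term is small compared with $\frac\lambda4\int\phi^4$. The error is then $O(\varepsilon^2|\log\varepsilon|^c)$.

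# 6 The leading lattice artefact

**Proof. (of Theorem 1.3)**

**Computation of $L_1$.** By Proposition 3.2, $L^{[0,1]}=L^{[1,1]}=0$. By their dimensions, $L^{[2,1]}$ is a multiple of $\int\phi^4$ and $L^{[3,1]}$ is a multiple of $\int\phi^2$.

In lattice units, comparison with the continuum integral gives $I_2=\mathrm{const}/t+\xi+o(1)$. So (3.9) yields

$$L^{[2,1]}=\frac{\delta\lambda}4\int\phi^4,\qquad\delta\lambda:=-9\xi\lambda^2.$$

At third order, the cumulant expansion gives

$$u_2^{[3]}(t,0)=-\tfrac32\lambda\tilde m^2I_2+\lambda^3v(t),$$

where $v$ depends on $t$ only. On the other hand, the uniqueness in Lemma 3.1 gives

$$V^{[3,1]}=\delta\lambda\,\partial_\lambda V^{[2,0]}+L^{[3,1]},$$

with the derivative taken at fixed $M^2$. By Lemma 3.3, the only dependence of $V_{\mu,2}^{[3,1]}(0)$ on $\mu$ is the term $-9\alpha\xi\lambda^3\log\mu$. The term of degree zero in $v$ must therefore be $\frac12c_*-9\alpha\xi\log t$ for some constant $c_*$.

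Substituting $t=\varepsilon\mu$ and taking the finite part, we get

$$L^{[3,1]}=\tfrac12\big(-3\xi\lambda\tilde m^2+c_*\lambda^3-18\alpha\xi\lambda^3\log\varepsilon\big)\int\phi^2.$$

This is the stated formula, since $15\alpha=45/(8\pi^2)$.

**The rate.** The upper bound follows from (1.3) and (4.4). Let $\mathfrak D$ be the first-order martingale of the functional $\int\phi^2$. Since $\xi\ne0$, the lower bound follows once we find a bounded function $F$ of finitely many modes with $\mathbb E[F\mathfrak D_\mu]\neq0$ for large $\mu$.

Suppose there is none. Let $g$ be bounded. Integrating out $\zeta_\mu$ turns $g(\varphi_\mu)$ into a bounded function of the modes $|p|\le\mu$. Hence

$$\mathbb E[g(\varphi_\mu)\mathfrak D_\mu]=\mathbb E[g(\varphi_\mu)\mathfrak D_{2\mu}]=0,$$

so $\mathfrak D=0$. By (4.4), for any $A$ and large $\ell^*$, the functional $Y:=\sum_{\ell\le\ell^*}V_\mu^{[\ell,1]}$ satisfies $\|Y(\varphi_\mu)-\mathbb EY(\varphi_\mu)\|_{L^2}\lesssim\mu^{-A}$.

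Let $\tilde\pi_\mu\propto e^{-\tilde U}\gamma_\mu$ be the truncated version of $\pi_\mu$. It is within $O(\eta_\mu)$ of the law of $\varphi_\mu$. Put $\Psi(\phi):=Y(\tau\circ\phi)-\mathbb EY(\varphi_\mu)$. Since $|\Psi|\lesssim\mu^5$, we also have $\|\Psi\|_{L^2(\tilde\pi_\mu)}\lesssim\mu^{-A}$ for large $\ell^*$. Integration by parts along the vector field $\chi_\mu\phi$ gives

$$\tilde\pi_\mu\big(\langle\chi_\mu\phi,\mathrm D\Psi\rangle\big)=\tilde\pi_\mu\Big(\Psi\Big[\int|\nabla\phi|^2+\langle\chi_\mu\phi,\mathrm D\tilde U\rangle-\sum_p\chi_\mu(p)\Big]\Big)=O(\mu^{4-A}).\tag{6.1}$$

For this insertion, $V^{[3,1]}=\int\phi^2$ and the lower orders vanish. Apply the first bound in (3.10) to the terms with $\ell\ge4$, using $n\le8(\ell+1)$ and $\kappa\le1/100$. On $\mathcal B_\mu$ it gives

$$\langle\chi_\mu\phi,\mathrm D\Psi\rangle=2\langle\phi,\chi_\mu\phi\rangle+O(\mu^{1/2}).$$

The noise $\zeta_\mu$ is independent of $\varphi$ and centred, so

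$$\mathbb E\langle\varphi_\mu,\chi_\mu\varphi_\mu\rangle\ge\sum_{p\neq0}\frac{\chi_\mu^2(1-\chi_\mu)}{|p|^2}\gtrsim\mu.$$

The complement of $\mathcal B_\mu$ is negligible under both measures. The left-hand side of (6.1) is therefore $\gtrsim\mu$, which is a contradiction for $A>3$. □

# A Multipliers and asymptotic expansions

**Lemma A.1.** *Let $1\le s\lesssim1/\varepsilon$. Let $\sigma$ be a smooth function of $j$ momenta, periodic if $\varepsilon>0$. Suppose that it is supported where $|p_i|\lesssim s$ and that $|\partial^\beta\sigma|\lesssim s^{-|\beta|}$ for all $\beta$.*

*Then its kernel on $\Lambda_\varepsilon^j$ has $L^1$ norm $\lesssim1$, supremum $\lesssim s^{3j}$ and first absolute moment $\lesssim1/s$. Moreover,*

$$\sum_p\sigma(p)=\int\sigma(p)\frac{\mathrm dp}{(2\pi)^{3j}}+O(s^{-\infty}).$$

**Proof.** Integration by parts bounds the infinite volume kernel by $C_As^{3j}(1+s|x|)^{-A}$. The torus kernel is its periodisation, which gives the first three bounds. Evaluating the periodisation at $x=0$ gives the last claim. □

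Applied to $\chi_{2\mu}$, the lemma gives Bernstein's inequality on $H_\mu$; for $\mu=2/\varepsilon$ that inequality is immediate. With $j=n-1$, it bounds an $n$-linear functional and its derivatives on $L^\infty$ in terms of its kernel in momentum space.

**Lemma A.2.** *Let $S$ be log-homogeneous of degree $d$. Then $\mu\partial_\mu v=S$ has a log-homogeneous solution of degree $d$. It is unique up to a homogeneous polynomial in $p$ of degree $d$.*

**Proof.** Subtract from each coefficient $S_j$ its Taylor polynomial of degree $d$, which is zero if $d<0$. Call the result $S'$. Then $-\int_\mu^\infty S'(s,p)\,\mathrm ds/s$ converges together with all its $p$-deriv, locally uniformly. The substitution $s=\mu s'$ shows that it is log-homogeneous.

The subtracted terms $\mu^{d-|\beta|}(\log\mu)^jp^\beta$ have elementary log-homogeneous primitives. Finally, a log-homogeneous function that does not depend on $\mu$ equals its finite part, as one sees by expanding it for $\mu\to\infty$. □

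We say that $u(t,p)$ *has the expansion* $\sum_{d\ge d_0}u_d$ if each $u_d$ is log-homogeneous of degree $d$ and, for all $d_1,\beta,C$,

$$\Big|\partial_p^\beta\Big(u-\sum_{d<d_1}u_d\Big)\Big|\lesssim t^{d_1-|\beta|-1/2}\qquad\text{for }|p|\le Ct\text{ and small }t.\tag{A.1}$$

Expansions are unique. They are preserved by products, by linear substitutions of the momenta, and by integration over a momentum supported where $|q|\lesssim t$. The last operation raises degrees by three.

**Lemma A.3.** *Let $u$ be smooth in $p$. Suppose that $t\partial_tu$ has the expansion $\sum_{d\ge d_0}S_d$ with $d_0\le0$. Then $u$ has an expansion $\sum_{d\ge d_0}u_d$ with $t\partial_tu_d=S_d$.*

**Proof.** Fix $d_1\ge1$ and $C$. Subtract from $u$ the primitives of the $S_d$, $d<d_1$, given by Lemma A.2. The difference $r$ satisfies

$$|t\partial_t\partial_p^\beta r|\lesssim t^{d_1-|\beta|-1/2}\qquad\text{for }|p|\le Ct,\ t\le t_0.$$

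For $|\beta|\ge d_1$, integration from $t_0$ down to $t$ gives $|\partial_p^\beta r|\lesssim t^{d_1-|\beta|-1/2}$.

For $|\beta|<d_1$, the derivative $\partial_p^\beta r(t,0)$ converges as $t\to0$, with error $O(t^{d_1-|\beta|-1/2})$. Subtract from $r$ the polynomial of degree less than $d_1$ that has these limits as its derivatives at zero. Add its homogeneous parts to the corresponding primitives. Taylor's formula then gives (A.1) for the remaining $\beta$. □
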